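\documentclass{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\h}{\mathscr H}
\newcommand{\br}{\overline}
\newcommand{\one}{\mathbf 1}
\newcommand{\NED}{\mathit{NED}}
\newcommand{\CNED}{\mathit{CNED}}
\newcommand{\QCH}{\mathit{QCH}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Removable sets in space]{Removable sets in space: linked chains and positive volume}
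\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ntalampekos proved that closed $\CNED$ sets are quasiconformally removable and that a countable union of such sets is $\CNED$. He asked whether every removable set is $\CNED$, and in the plane an affirmative answer was recently announced. We show that the answer is negative in every dimension $n\geq 3$. There is a tame Cantor set of Hausdorff dimension $n-1$ that is removable for quasiconformal homeomorphisms, and even for quasiconformal embeddings of its complement, but is not $\CNED$ and is not removable for continuous $W^{1,p}$ functions for any $p$. The example comes from a new removability criterion based on linking. In the opposite direction, we prove that no set of positive volume is removable, answering questions of Bishop and of Ntalampekos--Wu.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

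\section{Introduction}

\subsection{Definitions}
Except when we discuss the plane, we assume that $n\geq 3$. Let $E\subset \R^n$. Suppose that, for any two disjoint continua, the conformal modulus of the family of curves joining them equals the modulus of the subfamily of curves whose traces meet $E$ in a countable set. Then $E$ is called \textit{countably negligible for extremal distances}, or $\CNED$. If the same holds for the subfamily of curves that miss $E$ apart from their endpoints, then $E$ is called $\NED$. Every $\NED$ set is $\CNED$.

We will compare these conditions with three notions of removability for a closed set $E$. The set is \textit{$\QCH$-removable} if each homeomorphism of $\R^n$ that is quasiconformal off $E$ is quasiconformal. It is \textit{removable for quasiconformal embeddings} if each quasiconformal embedding of $\R^n\setminus E$ extends to a quasiconformal homeomorphism of the sphere $\widehat{\R}^n=\R^n\cup\{\infty\}$. It is \textit{removable for continuous $W^{1,p}$ functions} if $C(\R^n)\cap W^{1,p}(\R^n\setminus E)\subset W^{1,p}(\R^n)$.

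\subsection{Negligibility and removability}
Ntalampekos \cite{Nta24b} introduced $\CNED$ sets and proved that closed $\CNED$ sets are $\QCH$-removable. In \cite{Nta24a} he showed that the class contains the sets of $\sigma$-finite Hausdorff $(n-1)$-measure and the boundaries of domains with $n$-integrable quasihyperbolic distance, whose removability was known from \cite{Geh62,JS00}. He also proved that countable unions of closed $\CNED$ sets are $\CNED$ \cite[Theorem 1.2]{Nta24a}, which led to the general removability theorem \cite[Theorem 1.7]{Nta24a}. He then asked whether all $\QCH$-removable sets are $\CNED$ \cite[Problem 1.12]{Nta24a}.

Very recently, Ntalampekos \cite{Nta26} proved that a compact subset of $\R^n$, $n\geq 2$, is $\CNED$ precisely when it is removable for continuous $W^{1,n}$ functions. Combined with a theorem announced by OpenAI \cite{OAI26}, this solves the problem affirmatively for compact sets in the plane. Our proofs do not use these two papers.

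For embeddings the corresponding question is much older. By Ahlfors--Beurling \cite{AB50}, a compact planar set is removable for quasiconformal embeddings if and only if it is $\NED$. For $n\geq 3$ the sufficiency of the $\NED$ condition is due to Aseev--Sy\v{c}ev \cite{AS74} and Vodopyanov--Goldshtein \cite{VG77}, while its necessity has remained open; see \cite[Section 1.2]{Nta24a}.

\subsection{Examples of removable sets}
We show that both necessity statements fail in all dimensions $n\geq 3$, and that one set refutes them simultaneously. A Cantor set is \textit{tame} if some homeomorphism of $\R^n$ maps it into a line.

\begin{theorem}\label{theorem:main}
Let $n\geq 3$ and let $h\colon(0,\infty)\to(0,\infty)$ be a non-decreasing function with $h(t)/t^{n-1}\to0$ as $t\to 0$. There exists a tame Cantor set $E\subset \R^n$ with $\h^h(E)=0$ that has the following properties.
\begin{enumerate}[\upshape(i)]
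\item\label{main:i} For each domain $\Omega\subset\R^n$ and each $K\geq 1$, every $K$-quasiconformal embedding $f\colon\Omega\setminus E\to\widehat{\R}^n$ extends to a $K$-quasiconformal embedding of $\Omega$. In particular, $E$ is $\QCH$-removable and removable for quasiconformal embeddings.
\item\label{main:ii} There exists a compactly supported continuous function $u\colon \R^n\to\R$ that is smooth with $|\nabla u|<1$ in $\R^n\setminus E$, but $u\notin W^{1,1}_{\loc}(\R^n)$. In particular, $E$ is not removable for continuous $W^{1,p}$ functions for any $p\in[1,\infty]$, and $E$ is neither $\CNED$ nor $\NED$.
\end{enumerate}
\end{theorem}

The size of $E$ is optimal: a suitable choice of $h$ gives Hausdorff dimension $n-1$, whereas sets of $\sigma$-finite $\h^{n-1}$-measure are $\CNED$. The range of dimensions is optimal by the theorem of Ahlfors--Beurling. Theorem \ref{theorem:main} also separates quasiconformal from Sobolev removability in space, a problem discussed in \cite{JS00}. Moreover, a homeomorphism that is quasiconformal off $E$ must map $E$ to a null set, so \cite[Question 1.13]{Nta24a} has a negative answer for $n\geq 3$. The same phenomenon occurs for the analogues of Jordan curves.

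\begin{corollary}\label{corollary:sphere}
For each $n\geq3$ there exists a homeomorphism of $\R^n$ that maps the unit sphere onto a $\QCH$-removable set that is not $\CNED$.
\end{corollary}

The mechanism behind these results is simple. A continuous function may take unrelated values on two disjoint rings, but an injective map cannot pull the rings apart if they are linked. In Section \ref{section:criterion} we describe a periodic \textit{chain mail} made of disjoint linked pieces, and we call a closed set \textit{chain-porous} if it misses arbitrarily fine copies of the chain mail. This gives the following extension of \cite[Theorem 1.7]{Nta24a}.

\begin{theorem}\label{theorem:unions}
Let $n\geq 3$ and let $E\subset\R^n$ be a closed set that is covered by countably many closed sets, each of which is $\CNED$ or chain-porous. Then $E$ is $\QCH$-removable.
\end{theorem}

The extension is strict, because the set of Theorem \ref{theorem:main} is chain-porous. Linking has served before as an obstruction in quasiconformal geometry, notably in the work of Freedman--Skora \cite{FS87} and Semmes \cite{Sem96}.

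\subsection{Examples of non-removable sets}
Closed $\CNED$ sets have measure zero. After Theorem \ref{theorem:main} one may wonder whether even this much is necessary for removability. In the plane it is, thanks to the Beltrami equation. Bishop \cite{Bis98}, who constructed totally disconnected non-removable sets in $\R^3$, asked whether every set of positive volume in $\R^3$ is non-removable. Ntalampekos--Wu \cite[Question 1]{NW20} asked, more strongly and in all dimensions, for a homeomorphism that is quasiconformal off the given set and maps the set, or a subset of positive measure, to a null set. In the plane such a subset was found by Kaufman--Wu \cite{KW96}. We answer both questions.

\begin{theorem}\label{theorem:positive}
For each $n\geq 3$ there exists $K=K(n)$ with the following property. If $E\subset\R^n$ is a compact set of positive measure and $\theta>0$, then there exist a compact set $E'\subset E$ with $m_n(E\setminus E')<\theta$ and a homeomorphism $f$ of $\R^n$ that is $K$-quasiconformal in $\R^n\setminus E$ and satisfies $m_n(f(E'))=0$. In particular, every $\QCH$-removable set has measure zero.
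\end{theorem}

Our substitute for the Beltrami equation is the next theorem. The point is that $K$ does not depend on $F$ and that nothing is assumed about the shape of $U$.

\begin{theorem}\label{theorem:correction}
For each $n\geq 3$ there exists $K=K(n)$ with the following property. Let $W\subset \R^n$ be a bounded open set and let $F$ be an orientation-preserving smooth diffeomorphism of $\R^n$ that is conformal outside a compact subset of $W$. Then there exists $\varepsilon>0$ such that for every open set $U\subset\R^n$ with $m_n(U\cap W)\leq \varepsilon$ there is a quasiconformal homeomorphism of $\R^n$ that equals $F$ outside $W$ and is $K$-quasiconformal in $U$.
\end{theorem}

Theorem \ref{theorem:main} and Corollary \ref{corollary:sphere} are proved in Section \ref{section:example}. Theorems \ref{theorem:correction} and \ref{theorem:positive} are proved in Sections \ref{section:correction} and \ref{section:positive}, which are independent of Sections \ref{section:criterion} and \ref{section:example}.

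\subsection{Open problems}
In the plane, the $\CNED$ characterization implies that removability is local and is preserved by finite unions \cite{Nta26}. Theorem \ref{theorem:main} closes this route in space, and we do not settle the following.

\begin{problem}
Let $n\geq 3$. Is the union of two compact $\QCH$-removable sets $\QCH$-removable? Is $\QCH$-removability a local property?
\end{problem}

We also do not know whether one can take $E'=E$ in Theorem \ref{theorem:positive}.

\section{Preliminaries}

\subsection{Notation}
We write $m_n$ for Lebesgue measure, $N_r(X)$ for the open $r$-neighborhood of a set $X$, and $\one_X$ for its indicator function. The Hausdorff measure and content with gauge $h$ are $\h^h$ and $\h^h_\infty$; they have the same null sets. The operator norm of a matrix is $\|\cdot\|$, and $|\cdot|$ is the Euclidean norm of vectors, matrices, and higher derivatives. Smooth means $C^\infty$. A \textit{cell} is the image of the closed unit ball of $\R^n$ under a smooth embedding into $\R^n$.

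\subsection{Quasiconformal maps}
A topological embedding $f$ of an open set $\Omega\subset\R^n$ into $\R^n$ is \textit{$K$-quasiconformal} if $f\in W^{1,n}_{\loc}(\Omega)$ and $\|Df\|^n\leq K|J_f|$ a.e. The definition extends to maps into $\widehat\R^n$ by means of M\"obius transformations. We need the following standard facts.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{q:measure} If $f$ is $K$-quasiconformal, then $\int_\Omega\|Df\|^n\leq Km_n(f(\Omega))$, and both $f$ and $f^{-1}$ preserve null sets \cite[Section 33]{Vai71}.
\item\label{q:oscillation} If $A$ is a continuum in an open set $V$ and $f\colon V\to\R^n$ is quasiconformal, then
\[(\diam f(A))^n\leq C(A,V)\int_V\|Df\|^n,\]
and the constant is unchanged if a similarity is applied to $(A,V)$. For concentric balls this is Gehring's oscillation estimate \cite{Geh62}, obtained from the Sobolev embedding on spheres and the openness of $f$. The general case follows by covering $A$ with finitely many balls.
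\item\label{q:compact} A sequence of $K'$-quasiconformal homeomorphisms of $\R^n$ that coincide outside a fixed compact set has a subsequence converging uniformly to a $K'$-quasiconformal homeomorphism. If the maps are eventually $K$-quasiconformal in a ball, then so is the limit \cite[Sections 19--21 and 37]{Vai71}.
\item\label{q:reshetnyak} If $B$ is a ball and $f\in W^{1,n}_{\loc}(B;\R^n)$ satisfies $\|Df\|^n\leq KJ_f$ a.e., then $f$ has a continuous representative, which is constant or open \cite{Res89}.
\item\label{q:cned} If $E$ is a closed $\CNED$ set and an embedding $f\colon\Omega\to\R^n$ is $K$-quasiconformal in $\Omega\setminus E$, then $f$ is $K$-quasiconformal. Indeed, $f$ is quasiconformal by the main theorem of \cite{Nta24b}, and $m_n(E)=0$ by \cite[Lemma 2.5]{Nta24a}.
\end{enumerate}

\subsection{Linking}
We use singular homology with integer coefficients.

\begin{lemma}\label{lemma:linking}
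Let $W\subset\R^n$ be an open set with $H_1(W)=0$, let $\beta\subset W$ be compact, and let $\alpha$ be a loop in $W\setminus\beta$ that is not null-homologous in $\R^n\setminus \beta$. Then for every embedding $f\colon W\to\R^n$ the convex hull of $f(\alpha)$ intersects $f(\beta)$.
\end{lemma}

\begin{proof}
The set $W'=f(W)$ is open, by the invariance of domain. Let $\beta'=f(\beta)$. The boundary maps, excision, and $f$ give isomorphisms
\begin{align*}
H_1(\R^n\setminus\beta)&\cong H_2(\R^n,\R^n\setminus\beta)\cong H_2(W,W\setminus\beta)\\
&\cong H_2(W',W'\setminus\beta')\cong H_2(\R^n,\R^n\setminus\beta')\cong H_1(\R^n\setminus\beta').
\end{align*}
Write $\alpha=\partial c$, where $c$ is a $2$-chain in $W$. Following $c$ through these isomorphisms, we see that $[\alpha]$ is sent to $[f\circ\alpha]$, so the latter class is non-zero. Since $f\circ\alpha$ is contractible in its convex hull, the hull must intersect $\beta'$.
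\end{proof}

\section{A criterion for removability}\label{section:criterion}

\subsection{The chain mail}
Let $e_1,\dots,e_n$ be the standard basis and set $e_{n+1}=e_1$. Let $\alpha_i$ be the circle with center $5e_i$ and radius $2$ in the plane spanned by $e_i$ and $e_{i+1}$. Let $\beta_i$ be the $(n-2)$-sphere with center $-5e_i$ and radius $2$ in the hyperplane $e_{i+1}^\perp$. Define
\[A=\bigcup_{i=1}^n\big([-3e_i,3e_i]\cup\alpha_i\cup\beta_i\big)\quad\text{and}\quad \mathcal Z=12\Z^n.\]
Since $n\geq 3$, the sphere $\beta_i$ is connected. As $3e_i\in\alpha_i$ and $-3e_i\in\beta_i$, the set $A$ is a continuum containing $0$.

The circle $\alpha_i$ crosses $e_{i+1}^\perp$ transversally at $7e_i$, which is the center of $\beta_i+12e_i$, and at $3e_i$, which lies outside that sphere. Thus $\alpha_i$ and $\beta_i+12e_i$ are disjoint and have linking number $\pm1$. Both lie in the ball $\br B(6e_i,3)$. There is one such ball for each edge of the lattice $\mathcal Z$; these balls are pairwise disjoint and each of them meets only its own edge. The ball $\br B(6e_i,3)$ meets the segments of $A+\mathcal Z$ only at $3e_i\notin\beta_i+12e_i$ and at $9e_i\notin\alpha_i$. It follows that the sets $A+z$, $z\in\mathcal Z$, are pairwise disjoint. We fix $c_0>0$ so that the sets $N_{3c_0}(A)+z$, $z\in\mathcal Z$, are pairwise disjoint as well, and we set
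\[V=N_{c_0}(A)\quad\text{and}\quad \mathcal M=\br V+\mathcal Z.\]

\begin{definition}
A closed set $E\subset \R^n$ is \textit{chain-porous} if there exist similarities $S_k$, $k\in\N$, with ratios $\delta_k\to0$, such that $E\cap S_k(\mathcal M)=\emptyset$ for each $k\in \N$.
\end{definition}

Every ball of radius $C(n)\delta_k$ contains one of the sets $S_k(V+z)$. Hence a chain-porous set has no Lebesgue density points and has measure zero.

\begin{theorem}\label{theorem:criterion}
Let $E\subset\R^n$ be chain-porous and let $\Omega\subset\R^n$ be a domain.
\begin{enumerate}[\upshape(i)]
\item\label{criterion:i} Every embedding $f\colon\Omega\to\R^n$ that is $K$-quasiconformal in $\Omega\setminus E$ is $K$-quasiconformal in $\Omega$.
\item\label{criterion:ii} If $E$ is compact and totally disconnected, then every $K$-quasiconformal embedding $f\colon\Omega\setminus E\to\widehat\R^n$ extends to a $K$-quasiconformal embedding of $\Omega$.
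\end{enumerate}
\end{theorem}

\subsection{Proof of the criterion}
Both parts rely on the following lemma.

\begin{lemma}\label{lemma:sobolev}
Let $E$ be chain-porous, $B$ be an open ball, and $W$ be an open set with $B\setminus E\subset W\subset B$ and $H_1(W)=0$. If $f\colon W\to\R^n$ is a bounded embedding that is quasiconformal in $B\setminus E$, then $f\in W^{1,n}_{\loc}(B)$.
\end{lemma}

\begin{proof}
Fix a ball $B'$ with $\br{B'}\subset B$. Consider the cubes $S_k(z+[0,12]^n)$, $z\in\mathcal Z$, that intersect $B'$, and let $S_k(\mathcal Z_k)$ be the set of their vertices. For large $k$ the sets $S_k(V+z)$, $z\in\mathcal Z_k$, are disjoint subsets of $B\setminus E$. Set $d_z=\diam f(S_k(A+z))$. By \ref{q:oscillation} and \ref{q:measure},
\begin{equation}\label{eq:sum}
\sum_{z\in\mathcal Z_k}d_z^n\leq C(n)\int_{B\setminus E}\|Df\|^n<\infty.
\end{equation}
Suppose that $z$ and $z'=z+12e_i$ lie in $\mathcal Z_k$. By Lemma \ref{lemma:linking}, applied to $S_k(\alpha_i+z)$ and $S_k(\beta_i+z')$, the convex hull of $f(S_k(A+z))$ intersects $f(S_k(A+z'))$. This hull has diameter $d_z$, so
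\begin{equation}\label{eq:edge}
|f(S_k(z))-f(S_k(z'))|\leq d_z+d_{z'}.
\end{equation}

Let $f_k$ be the continuous map that agrees with $f$ at the vertices and is given in each cube by multilinear interpolation. By \eqref{eq:edge}, in each cube $|Df_k|$ is at most $C(n)\delta_k^{-1}\max d_z$, where the maximum is over the vertices of the cube. By \eqref{eq:sum} and the boundedness of $f$, the maps $f_k$ are uniformly bounded and form a bounded sequence in $W^{1,n}(B')$. Since $f$ is continuous in the open set $B'\setminus E$, we have $f_k\to f$ there, and hence a.e.\ in $B'$. By weak compactness, $f\in W^{1,n}(B')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:criterion}]
For \ref{criterion:i}, apply Lemma \ref{lemma:sobolev} with $W=B$ to each ball $B$ with $\br B\subset\Omega$, and recall that $m_n(E)=0$.

For \ref{criterion:ii}, let $B$ be such a ball and set $W=B\setminus E$. In the one-point compactification of $B$, which is an $n$-sphere, the complement $Y$ of $W$ is a compact set of topological dimension zero. By Alexander duality, $W$ is connected and $H_1(W)\cong\check H^{n-2}(Y)=0$, since $n\geq 3$. Choose $y\in\Omega\setminus(\br B\cup E)$ and a M\"obius transformation $T$ such that $T(f(y))=\infty$ and $T\circ f$ preserves orientation in $W$. Since $f$ is open and injective, $T\circ f$ is bounded in $W$. By Lemma \ref{lemma:sobolev} and \ref{q:reshetnyak}, it extends to a continuous open map of class $W^{1,n}_{\loc}(B)$ that satisfies the distortion inequality with constant $K$.

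As $\Omega\setminus E$ is dense in $\Omega$, these local extensions give a continuous open map $f\colon\Omega\to\widehat\R^n$. It remains to prove injectivity. If it fails, there are disjoint open sets $U_1,U_2\subset\Omega$ such that the open set $G=f(U_1)\cap f(U_2)$ is non-empty. Each of the sets $f(U_i\setminus E)\cap G$ is open and dense in $G$, so they intersect. This contradicts the injectivity of $f$ in $\Omega\setminus E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:unions}]
Let $E_i$, $i\in\N$, be the covering sets and let $f$ be a homeomorphism of $\R^n$ that is $K$-quasiconformal off $E$. Let $G\subset E$ be the closed set of points that have no neighborhood in which $f$ is $K$-quasiconformal. If $G\neq\emptyset$, the Baire category theorem gives an open ball $B$ and $i\in\N$ with $\emptyset\neq G\cap B\subset E_i$. Then $f$ is $K$-quasiconformal in $B\setminus E_i$, and hence in $B$, by \ref{q:cned} or Theorem \ref{theorem:criterion} \ref{criterion:i}. This is a contradiction.
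\end{proof}

\section{A removable set that is not negligible}\label{section:example}

Fix $h$ as in Theorem \ref{theorem:main}. For $u\in C_c^\infty(\R^n)$ consider the compact set
\[\Sigma(u)=\{x\in\R^n:|\nabla u(x)|\geq1\}.\]
We show that a uniformly small change of $u$ can move $\Sigma(u)$ off a fine chain mail, and that another one can break it into small thin pieces. The second step should be compared with \cite[Corollary 1.4]{Nta26}, by which every compact set that is not $\CNED$ has a totally disconnected compact subset that is not $\CNED$.

\begin{lemma}\label{lemma:flatten}
Let $u\in C_c^\infty(\R^n)$, let $O\supset\Sigma(u)$ be open, and let $\varepsilon>0$. Each of the following can be achieved by a function $\widetilde u\in C_c^\infty(\R^n)$ with $|\widetilde u-u|<\varepsilon$ in $\R^n$ and $\widetilde u=u$ outside $O$.
\begin{enumerate}[\upshape(i)]
\item\label{flatten:i} $\Sigma(\widetilde u)\subset O\setminus\delta\mathcal M$, where $\delta>0$ is any sufficiently small number.
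\item\label{flatten:ii} $\Sigma(\widetilde u)$ lies in the interior of a set $G\subset O$ that is a finite union of disjoint cells of diameter less than $\varepsilon$ and satisfies $\h^h_\infty(G)<\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Observe that if $\chi\in C_c^\infty(O)$, $0\leq\chi\leq1$, and $\chi=1$ on $\Sigma(u)$, then
\begin{equation}\label{eq:room}
\max_{\R^n}\,(1-\chi)|\nabla u|<1.
\end{equation}

For \ref{flatten:i}, fix such a function $\chi$. Let $\zeta\in C_c^\infty(N_{3c_0}(A))$ be equal to $1$ on $N_{2c_0}(A)$ and define $\pi(x)=x+\sum_{z\in\mathcal Z}\zeta(x-z)(z-x)$. Then $\pi(x)-x$ is bounded and $\pi$ is locally constant near $\mathcal M$. The functions $u_\delta(x)=u(\delta\pi(x/\delta))$ converge uniformly to $u$ as $\delta\to0$. Set $\widetilde u=u+\chi(u_\delta-u)$. Then $\Sigma(\widetilde u)\subset O$, and on $\delta\mathcal M$ we have
\[\nabla\widetilde u=(1-\chi)\nabla u+(u_\delta-u)\nabla\chi.\]
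By \eqref{eq:room}, this has norm less than $1$ if $\delta$ is small.

For \ref{flatten:ii}, note that $\nabla u\neq0$ on $\Sigma(u)$. Hence we can cover $\Sigma(u)$ by open sets $P_1,\dots,P_l\subset O$ of diameter less than $\varepsilon$, such that $P_i$ has a smooth bi-Lipschitz chart onto $(-1,1)^{n-1}\times I_i$, where $I_i$ is an open interval and the last coordinate is $u$. Choose non-negative $\psi_i\in C_c^\infty(P_i)$ so that $\chi=\sum_i\psi_i$ is as above.

Let $0<s<\varepsilon$ and choose pairwise disjoint finite sets $T_1,\dots,T_l\subset\R$. If each $T_i$ is sufficiently dense in the interval $u(\R^n)$, then for every small $\rho>0$ there are smooth staircase functions $\theta_i\colon\R\to\R$ with $\theta_i'=0$ outside $N_\rho(T_i)$ and $|\theta_i(t)-t|\leq s$ for $t\in u(\R^n)$. Set $\widetilde u=u+\sum_i\psi_i(\theta_i(u)-u)$. Then $|\widetilde u-u|\leq s$ and
\[\nabla\widetilde u=(1-\chi)\nabla u+\sum_{i}(\theta_i(u)-u)\nabla\psi_i+\sum_i\psi_i\theta_i'(u)\nabla u.\]
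By \eqref{eq:room} we may fix $s$, and then the sets $T_i$, so that the first two terms together have norm less than $1$. Thus, for small $\rho$, the set $\Sigma(\widetilde u)$ is covered by the compact sets
\[\supp\psi_i\cap\{|u-t|\leq\rho\},\qquad i\in\{1,\dots,l\},\quad t\in T_i\cap u(\supp\psi_i).\]
Using the chart, we enclose each of them in the interior of a cell contained in $P_i\cap\{|u-t|<2\rho\}$. The numbers $t$ are distinct, so the cells are disjoint if $\rho$ is small. Their union $G$ can be covered by $C\rho^{1-n}$ sets of diameter $\rho$, with $C$ independent of $\rho$. Therefore $\h^h_\infty(G)\leq C\rho^{1-n}h(\rho)<\varepsilon$ for small $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Choose $u_0\in C_c^\infty(\R^n)$ with $u_0(e_1)-u_0(0)=10$ and a closed ball $E_0$ centered at $0$ that contains $\supp u_0$ in its interior. For $k\geq1$ we apply the two parts of Lemma \ref{lemma:flatten} in succession, with $\varepsilon=2^{-k}$. Inductively, we obtain $u_k\in C_c^\infty(\R^n)$, $\delta_k\in(0,2^{-k})$, and a finite union $E_k$ of disjoint cells of diameter less than $2^{-k}$ such that
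\begin{gather*}
\Sigma(u_k)\subset\operatorname{int}E_k,\qquad E_k\subset(\operatorname{int}E_{k-1})\setminus\delta_k\mathcal M,\qquad\h^h_\infty(E_k)<2^{-k},\\
|u_k-u_{k-1}|<2^{1-k},\qquad u_k=u_{k-1}\text{ outside }E_{k-1}.
\end{gather*}
We take $\delta_k$ so small that no cell of $E_{k-1}$ lies in $\delta_k\mathcal M$. Then, by adding some tiny balls to $E_k$, we may assume that each cell of $E_{k-1}$ contains at least two cells of $E_k$. Hence $E=\bigcap_kE_k$ is a chain-porous Cantor set with $\h^h(E)=0$, and \ref{main:i} follows from Theorem \ref{theorem:criterion}.

The functions $u_k$ converge uniformly to a compactly supported continuous function $u$. Since $u=u_k$ outside $E_k$, the function $u$ is smooth with $|\nabla u|<1$ off $E$. If $u$ belonged to $W^{1,1}_{\loc}(\R^n)$, it would be $1$-Lipschitz, because $m_n(E)=0$. However, $u(e_1)-u(0)\geq6$. Closed $\CNED$ sets are removable for continuous $W^{1,n}$ functions \cite[Theorem 1.4]{Nta24a}, so $E$ is not $\CNED$. This proves \ref{main:ii}.

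Finally, we prove tameness. To the cells we assign round balls centered on the $x_1$-axis, with the same inclusion and disjointness relations and with diameters tending to $0$, starting with the ball $E_0$. These balls define a Cantor set $C$ in the axis. By the disk theorem \cite{Pal60}, applied repeatedly, any finite list of disjoint cells in a domain can be carried onto any other such list of the same length by a diffeomorphism with compact support in the domain. Thus there are diffeomorphisms $\Theta_k$ of $\R^n$, with $\Theta_0$ the identity, that map the balls of generation $k$ onto the corresponding cells and agree with $\Theta_{k-1}$ outside the balls of generation $k-1$. These maps and their inverses converge uniformly. The limit $\Theta$ is a homeomorphism of $\R^n$ with $\Theta(C)=E$, and it is a diffeomorphism off $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:sphere}]
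With the above notation, let $Q$ be a cube with $C\subset\partial Q$. The set $\Theta(\partial Q)$ is the image of the unit sphere under a homeomorphism of $\R^n$. It contains $E$, so it is not $\CNED$. On the other hand, it is the union of $E$ with countably many compact sets of finite $\h^{n-1}$-measure, and these are $\CNED$ by \cite[Theorem 1.5]{Nta24a}. By Theorem \ref{theorem:unions} it is $\QCH$-removable.
\end{proof}

\section{Correcting the dilatation on a small set}\label{section:correction}

In this section we prove Theorem \ref{theorem:correction}. We perturb $F$ at smaller and smaller scales, keeping its distortion below a bound that decreases as the density of $U$ at the current scale increases. To first order, the required perturbation solves a divergence equation. The errors are quadratic, and they are absorbed thanks to the strict concavity of the logarithm. Schemes with linear corrections and quadratic errors at each scale go back at least to Uchiyama \cite{Uch82}. When $n\geq3$ the linear equation can degenerate. Where it does, we lower the distortion by corrugations of the type used by Nash and Kuiper \cite{Nas54,Kui55}.

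\subsection{Logarithmic distortion and corrugations}
In this section diffeomorphisms are smooth and preserve orientation. Let $\mathcal S$ be the space of symmetric $n\times n$ matrices with trace zero and set $\Phi(H)=|H|^2/4$ for $H\in\mathcal S$. For a diffeomorphism $f$ define
\[H_f=\log\big(J_f^{-2/n}(Df)^TDf\big)\in\mathcal S\quad\text{and}\quad\Phi_f=\Phi(H_f).\]
Then $H_f$ vanishes exactly where $Df$ is conformal, and
\begin{equation}\label{eq:dilatation}
\|Df\|^n\leq \exp\big(n\sqrt{\Phi_f}\big)J_f.
\end{equation}
For $H\in\mathcal S$ and a matrix $B$ with $|B|\leq1/2$ let
\[T(H,B)=\log\big(\det(I+B)^{-2/n}(I+B)^Te^H(I+B)\big).\]
This is a smooth function and $T(H,0)=H$. If $v$ is a smooth vector field with $|Dv|\leq1/2$, then $\widetilde f=f\circ(\mathrm{id}+v)$ is a diffeomorphism and
\begin{equation}\label{eq:chain}
H_{\widetilde f}(x)=T\big(H_f(x+v(x)),Dv(x)\big).
\end{equation}
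The derivative of $G\mapsto\tr((\log G)^2)$ in the direction $G'$ is $2\tr(G^{-1}(\log G)G')$. Since $\tr H=0$, we obtain the Taylor expansion
\begin{equation}\label{eq:taylor}
\Psi(H,B)\coloneqq\Phi(T(H,B))-\Phi(H)=\tr(HB)+q_H(B)+O(|B|^3),
\end{equation}
locally uniformly in $H$, where $q_H$ is a quadratic form that depends smoothly on $H$.

If $H$ is a constant invertible matrix and $v=H^{-1}w$, then $\tr(HDv)=\dv w$. For singular $H$ we use the next lemma instead. It is related to Iwaniec's discovery that the linear dilatation is not lower semicontinuous in space \cite{Iwa98}, and to the theorem of Martin--Ghiba--Neff \cite{MGN17} that no strictly monotone function of $\Phi$ gives a rank-one convex energy when $n\geq3$.

\begin{lemma}\label{lemma:concave}
There exists $R=R(n)>0$ such that for every $H\in\mathcal S$ with $\det H=0$ and $\Phi(H)\geq R$ there are $p,\xi\in\R^n$ with
\[H\xi\neq0,\qquad p\cdot H\xi=0,\qquad q_H(p\xi^T)<0.\]
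\end{lemma}

\begin{proof}
After an orthogonal conjugation, $H=\operatorname{diag}(h_1,\dots,h_n)$, where $h_1>0$ is the largest eigenvalue, $h_2=0$, and $h_3<0$ is the smallest. Since $\tr H=0$, we have $1/n\leq|h_3|/h_1\leq n$, so both $h_1$ and $|h_3|$ tend to $\infty$ as $|H|\to\infty$. Set
\[t_1=|h_3|/h_1,\qquad t_2=-(n+1),\qquad t_3=1,\qquad\lambda_i=e^{h_i/2},\]
and let $\epsilon_i$ be the sign of $t_i$. Define $p_i=(|t_i|/\lambda_i)^{1/2}$ and $\xi_i=\epsilon_i(|t_i|\lambda_i)^{1/2}$ for $i\leq3$, and $p_i=\xi_i=0$ for $i>3$. Then $H\xi\neq0$ and $p\cdot H\xi=h_1t_1+h_3t_3=0$.

Write $(I+sp\xi^T)^Te^H(I+sp\xi^T)=e^H+sP+s^2Q$. The matrices $P,Q$ vanish outside the upper left $3\times3$ block. With all indices in $\{1,2,3\}$, we have
\[P_{ij}=(|t_it_j|\lambda_i\lambda_j)^{1/2}(\epsilon_i\lambda_j+\epsilon_j\lambda_i)\quad\text{and}\quad Q_{ii}=|t_i|\lambda_i\sum_j|t_j|\lambda_j.\]
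The eigenvalues $\lambda_1^2,\lambda_2^2,\lambda_3^2$ of the unperturbed block are distinct, so the perturbed eigenvalues are
\[\lambda_i^2+sP_{ii}+s^2\bigg(Q_{ii}+\sum_{j\neq i}\frac{P_{ij}^2}{\lambda_i^2-\lambda_j^2}\bigg)+O(s^3).\]
Their logarithms are $h_i+2t_is+c_is^2+O(s^3)$, where
\[c_i=-t_i^2+2\sum_{j\neq i}\frac{|t_it_j|\lambda_j}{\lambda_i-\epsilon_i\epsilon_j\lambda_j}.\]
As $|H|\to\infty$ we have $\lambda_1\to\infty$, $\lambda_2=1$, and $\lambda_3\to0$. Hence
\[c_1=-t_1^2+o(1)\quad\text{and}\quad c_3=-1-2t_1+2(n+1)+o(1),\]
so $c_1\leq0$ and $c_3\geq1/2$ when $|H|$ is large. The eigenvalues of $T(H,sp\xi^T)$ are obtained from the logarithms of all $n$ eigenvalues by subtracting their mean, which is $\frac2n\log(1+s\sum_it_i)$. Comparing the coefficients of $s^2$ in \eqref{eq:taylor} gives
\[4q_H(p\xi^T)=\sum_i(4t_i^2+2h_ic_i)-\frac4n\Big(\sum_it_i\Big)^2\leq C(n)-|h_3|.\]
This is negative when $|H|$ is large.
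\end{proof}

We fix this constant $R$ for the rest of the section.

\begin{lemma}\label{lemma:corrugation}
For each $M\geq R$ there exist $\tau>0$ and smooth maps $V_1,V_2\colon\mathcal S\times\R^n\to\R^n$, bounded together with each of their derivatives, such that if $R\leq\Phi(H)\leq M$ and $|\det H|\leq2\tau$, then for all $y\in\R^n$ we have
\[\tr(HD_yV_1(H,y))=0\quad\text{and}\quad\tr(HD_yV_2(H,y))+q_H(D_yV_1(H,y))=-1.\]
\end{lemma}

\begin{proof}
By compactness, it suffices to obtain the identities in a neighborhood of $Z=\{H\in\mathcal S:R\leq\Phi(H)\leq M,\ \det H=0\}$. Let $H_0\in Z$ and take $p,\xi$ from Lemma \ref{lemma:concave}. For $H$ near $H_0$ we have $H\xi\neq0$. Projecting $p$ to $(H\xi)^\perp$ and normalizing, we find a smooth function $p(H)$ with $p(H)\cdot H\xi=0$ and $q_H(p(H)\xi^T)=-2$. Cover $Z$ by finitely many such neighborhoods, with data $p_k,\xi_k$. Choose smooth functions $\zeta_k$, compactly supported in them, with $\sum_k\zeta_k^2=1$ near $Z$. Replacing $(p_k,\xi_k)$ successively by $(p_k/s_k,s_k\xi_k)$ with $s_k$ large, we may assume that $|H\xi_k|>|H\xi_l|$ whenever $l<k$ and $H\in\supp\zeta_k$. Define
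\[V_1(H,y)=\sum_k\zeta_k(H)\sin(\xi_k\cdot y)\,p_k(H).\]
Then $D_yV_1=\sum_k\zeta_k\cos(\xi_k\cdot y)p_k\xi_k^T$, and the first identity holds. Expanding the products of cosines, we obtain
\[q_H(D_yV_1)=-\sum_k\zeta_k(H)^2+\sum_\omega c_\omega(H)\cos(\omega\cdot y).\]
Here $\omega$ runs through the list of vectors $2\xi_k$ and $\xi_k\pm\xi_l$, $l<k$. The corresponding coefficient $c_\omega$ is smooth and supported in $\supp\zeta_k$, where $H\omega\neq0$. The second identity therefore holds for
\[V_2(H,y)=-\sum_\omega c_\omega(H)\sin(\omega\cdot y)\frac{H\omega}{|H\omega|^2}.\qedhere\]
\end{proof}

\subsection{The distortion bounds}
Let $\eta(x)=c\exp(-\sqrt{1+|x|^2})$, where $c$ is chosen so that $\int\eta=1$, and let $\eta_r(x)=r^{-n}\eta(x/r)$. Note that $\eta\leq1$ and $|\nabla^k\eta|\leq C(n,k)\eta$. We say that a function $a\colon\R^n\to[0,\infty)$ is \textit{$r$-slow} if
\[a(x)\leq e^{|x-y|/r}a(y)\quad\text{for all }x,y\in\R^n.\]
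The convolution of $\eta_r$ with a bounded non-negative function is $r$-slow. Sums, infima, and square roots of $r$-slow functions are $r$-slow, and an $r$-slow function is $r'$-slow for $r'<r$. For a vector field $w$ we define the function
\[[w]_r=r^{-1}|w|+|Dw|+r|\nabla^2w|.\]

\begin{lemma}\label{lemma:divergence}
Let $\psi$ be a smooth function that is bounded together with each of its derivatives. Let $a$ be a bounded measurable function such that $r^k|\nabla^k\psi(y)|\leq a(x)$ whenever $|x-y|\leq r$ and $k\in\{1,2,3\}$. Then there exists a smooth vector field $w$ with
\[\dv w=\psi-\eta_r*\psi\quad\text{and}\quad[w]_r\leq C(n)\,\eta_r*a.\]
\end{lemma}

\begin{proof}
By scaling we may assume that $r=1$. Let $\Gamma_0$ be the Newtonian kernel, normalized so that $\Delta\Gamma_0$ is the unit mass at $0$, and set $\Gamma=\Gamma_0-\Gamma_0*\eta$. Since $\eta$ is radial, Newton's theorem gives
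\[\Gamma(x)=\int_{|z|>|x|}(\Gamma_0(x)-\Gamma_0(z))\eta(z)\,dz.\]
Thus $|\Gamma|\leq|\Gamma_0|$, and for $|x|\geq1/2$ we have
\[|\Gamma(x)|\leq C|x|^{1-n}\int_{|x|}^\infty(s-|x|)s^{n-1}e^{-s}\,ds\leq C\eta(x).\]
The field $w=\Gamma*\nabla\psi$ has the required divergence, and $\nabla^kw=\Gamma*\nabla^{k+1}\psi$. For $k\leq2$, the contribution of $\R^n\setminus B(x,1/2)$ to this convolution at $x$ is at most $C\eta*a(x)$. The contribution of $B(x,1/2)$ is at most $C\inf_{B(x,1/2)}a\leq C\eta*a(x)$.
\end{proof}

\begin{lemma}\label{lemma:budget}
For each $L\geq2$ there exists $C_*=C_*(n,L)\geq1$ with the following property. Let $r_0>0$, $r_j=L^{-j}r_0$, $0<\varepsilon_0<1$, and let $U$ be an open set with $m_n(U)\leq\varepsilon_0r_0^n$. Then for $j\geq0$ there exist functions $\Lambda_j$, smooth vector fields $w_j$, and $r_j$-slow functions $a_j\leq1$ such that
\begin{enumerate}[\upshape(i)]
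\item\label{budget:i} $0\leq\Lambda_j\leq\log(1/\varepsilon_0)$ and $\Lambda_0\geq\log(1/\varepsilon_0)-1$,
\item\label{budget:ii} $\Lambda_j\to0$ locally uniformly in $U$, and
\item\label{budget:iii} $\Lambda_{j+1}\geq\Lambda_j+\dv w_j+a_j^2$ and $[w_j]_{r_j}\leq C_*a_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=\max\{\varepsilon_0,\one_U\}$ and let $X_0,X_1,\dots$ be independent random vectors with density $\eta$. Define
\[g_j(x)=\mathbb E\,g\Big(x+\sum_{i\geq j}r_iX_i\Big),\qquad\varphi_j=-\log g_j,\qquad\Lambda_j=\eta_{r_j}*\varphi_{j+1}.\]
Then $\varepsilon_0\leq g_j\leq1$ and $g_j=\eta_{r_j}*g_{j+1}$. In particular, $\varphi_j$ is $r_j^{-1}$-Lipschitz and $0\leq\Lambda_j\leq\log(1/\varepsilon_0)$. Since $g_j\to1$ locally uniformly in $U$ and the functions $\varphi_j$ are uniformly bounded, \ref{budget:ii} holds.

Let $\vartheta(t)=e^t-1-t\geq0$. For $c\in\R$ we have
\[\eta_{r_j}*\vartheta(c-\varphi_{j+1})=e^cg_j-1-c+\Lambda_j.\]
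At a point $x$ the right-hand side is smallest for $c=\varphi_j(x)$. Therefore the function
\[G_j\coloneqq\Lambda_j-\varphi_j=\inf_{c\in\R}\eta_{r_j}*\vartheta(c-\varphi_{j+1})\]
is non-negative and $r_j$-slow. As $g_0\leq\varepsilon_0+r_0^{-n}m_n(U)\leq2\varepsilon_0$ and $\Lambda_0\geq\varphi_0$, we obtain \ref{budget:i}.

For $k\in\{1,2,3\}$ the integral of $\nabla^k\eta$ vanishes, so for every $c\in\R$ we have
\[r_j^k|\nabla^k\Lambda_j(x)|\leq C(n)\,(\eta_{r_j}*|c-\varphi_{j+1}|)(x).\]
The choice $c=\varphi_{j+1}(x)$ bounds this by $C(n)L$. The choice $c=\varphi_j(x)$, together with $|t|\leq C(\vartheta(t)^{1/2}+\vartheta(t))$ and the Cauchy--Schwarz inequality, bounds it by $C(n)(G_j(x)^{1/2}+G_j(x))$. Thus, if $\gamma_j=\min\{1,G_j\}$, then
\[r_j^k|\nabla^k\Lambda_j|\leq C(n)L\gamma_j^{1/2}.\]
Since $\gamma_{j+1}$ is $r_{j+1}$-slow, Lemma \ref{lemma:divergence} applies with $\psi=\Lambda_{j+1}$, $r=r_j$, and $a=C(n,L)\gamma_{j+1}^{1/2}$. Let $w_j$ be the resulting field and set $a_j=(\eta_{r_j}*\gamma_{j+1})^{1/2}$. By the Cauchy--Schwarz inequality, $[w_j]_{r_j}\leq C_*a_j$. Finally,
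\[\Lambda_{j+1}-\dv w_j=\eta_{r_j}*\Lambda_{j+1}=\Lambda_j+\eta_{r_j}*G_{j+1}\geq\Lambda_j+a_j^2.\qedhere\]
\end{proof}

\subsection{The inductive step}

\begin{lemma}\label{lemma:step}
For each $M\geq R+3$ there exist $d\in(0,1)$ and $L\geq2$ such that for each $C_*\geq1$ there exists $\delta\in(0,1)$ with the following property. Let $r>0$, $f$ be a diffeomorphism of $\R^n$, $w$ be a smooth vector field, and $\sigma,a$ be $r$-slow functions with
\[\Phi_f\leq M,\qquad r|\nabla H_f|\leq\sigma\leq d,\qquad[w]_r\leq C_*a,\qquad a\leq1.\]
Then there exist a diffeomorphism $\widetilde f$ of $\R^n$, equal to $f$ outside $N_{4r}(\supp H_f)$, and an $r$-slow function $\widetilde\sigma$ such that $(r/L)|\nabla H_{\widetilde f}|\leq\widetilde\sigma\leq d$ and
\begin{equation}\label{eq:step}
\Phi_{\widetilde f}+\widetilde\sigma^2\leq\max\big\{R+3,\ \Phi_f+\sigma^2+\delta(\dv w+a^2)\big\}\quad\text{in }\R^n.
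\end{equation}
\end{lemma}

\begin{proof}
By scaling we may assume that $r=1$. We use parameters $\kappa,b,d,\delta\in(0,1)$ and $\nu,L\geq2$, which will be chosen in the order
\[\kappa,\qquad b,\qquad\nu\text{ and }d,\qquad L,\qquad\delta.\]
Only $\delta$ will depend on $C_*$, and we always require that $\delta C_*\leq\kappa b^2$. The constants $C,C_1,C_2,C_3$ depend only on $n$ and $M$.

\smallskip\noindent\textbf{Setup.}
Take $\tau,V_1,V_2$ from Lemma \ref{lemma:corrugation}. Fix a smooth, compactly supported, matrix-valued function $S$ on $\mathcal S$ such that $S(0)=0$ and
\[S(H)=H^{-1}\quad\text{if }R+1\leq\Phi(H)\leq M\text{ and }|\det H|\geq\tau.\]
Let $\rho\in C_c^\infty(B(0,1))$ be a standard mollifier and set $\br H=\rho*H_f$. Since $\Phi$ is convex and $\sigma$ is $1$-slow,
\begin{equation}\label{eq:mollify}
\Phi(\br H)\leq M\quad\text{and}\quad|\br H-H_f|+|\nabla\br H|+|\nabla^2\br H|\leq C\sigma.
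\end{equation}
Consider the set where the linear equation degenerates,
\[X=\{x\in\R^n:\Phi(\br H(x))\geq R+1,\ |\det\br H(x)|\leq\tau\}.\]
The function $\chi=\rho*\one_{N_2(X)}$ equals $1$ in $N_1(X)$ and is supported in $N_3(X)$. By \eqref{eq:mollify}, if $d$ is small, then the identities of Lemma \ref{lemma:corrugation} hold for $H=\br H(x)$ whenever $x\in N_3(X)$.

Let $\mu=\eta*\chi^2$, which is a $1$-slow function with $\mu\leq1$. If $x\in N_4(X)$, then $B(x,5)$ contains a unit ball on which $\chi=1$. Hence $\one_{N_4(X)}\leq C\one_{B(0,5)}*\chi^2$. Both $\one_{B(0,5)}$ and $\eta*\one_{B(0,5)}$ are at most $C\eta$, so
\begin{equation}\label{eq:mu}
\one_{N_4(X)}\leq C\mu\quad\text{and}\quad\eta*\one_{N_4(X)}\leq C\mu.
\end{equation}
By Lemma \ref{lemma:divergence}, with $\psi=\chi^2$ and the majorant $C\one_{N_4(X)}$, there exists a smooth field $\widetilde w$ with $\dv\widetilde w=\chi^2-\mu$ and $[\widetilde w]_1\leq C\mu$. Set
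\[u=\delta w+\kappa b^2\widetilde w\quad\text{and}\quad\alpha=\delta C_*a+\kappa b^2\mu.\]
Then $[u]_1\leq C\alpha$ and $\alpha\leq2\kappa b^2$.

\smallskip\noindent\textbf{The perturbation.}
Define
\[v(x)=\frac{b\chi(x)}{\nu}V_1(\br H(x),\nu x)+\frac{b^2\chi(x)^2}{\nu}V_2(\br H(x),\nu x)+S(\br H(x))u(x).\]
This field vanishes outside $N_4(\supp H_f)$. Write $Dv=B_1+B_2$, where
\[B_1=b\chi D_yV_1(\br H,\nu x)+b^2\chi^2D_yV_2(\br H,\nu x).\]
From \eqref{eq:mollify} and \eqref{eq:mu} we obtain
\begin{equation}\label{eq:v}
\begin{gathered}
|B_1|\leq Cb\mu,\qquad|v|+|B_2|\leq C(\alpha+\mu/\nu),\qquad|\nabla^2v|\leq C(\alpha+\nu\mu),\\
|B_2-S(\br H)Du|\leq C(\sigma\alpha+\mu/\nu).
\end{gathered}
\end{equation}
In particular, $|v|+|B_1|+|B_2|\leq C(b+1/\nu)\leq1/2$ if $b$ is small and $\nu$ is large. Thus $\widetilde f=f\circ(\mathrm{id}+v)$ is a diffeomorphism of $\R^n$.

\smallskip\noindent\textbf{The change of distortion.}
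Since $\sigma$ is $1$-slow, the matrix $H_f(x+v(x))$ is within $C\sigma|v|$ of $H_f(x)$ and within $C\sigma$ of $\br H(x)$. Since $\Psi(H,0)=0$, the derivative of $\Psi(H,B)$ in $H$ is at most $C|B|$ when $\Phi(H)\leq M$. Therefore \eqref{eq:chain} gives
\[\Phi_{\widetilde f}-\Phi_f\leq\Psi(\br H,B_1+B_2)+C\sigma(|v|+|Dv|).\]
By \eqref{eq:taylor}, the smoothness of $\Psi$, and Lemma \ref{lemma:corrugation},
\begin{align*}
\Psi(\br H,B_1+B_2)&\leq\Psi(\br H,B_1)+\tr(\br HB_2)+C|B_2|(|B_1|+|B_2|),\\
\Psi(\br H,B_1)&\leq-b^2\chi^2+Cb^3\chi^3.
\end{align*}
Set $\mathcal I=-b^2\chi^2+\tr(\br HS(\br H)Du)$. Using \eqref{eq:mu}, \eqref{eq:v}, $\sigma\leq d$, and $\alpha\leq2b^2$, we arrive at
\[\Phi_{\widetilde f}-\Phi_f\leq\mathcal I+C\big((b^3+\nu^{-1}+d)\mu+\sigma\alpha+\alpha^2\big).\]
We have $C\sigma\alpha\leq\sigma^2/2+C^2\alpha^2/2$ and $\alpha^2\leq2\delta^2C_*^2a^2+2b^4\mu$. Hence
\begin{equation}\label{eq:change}
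\Phi_{\widetilde f}-\Phi_f\leq\mathcal I+\tfrac12\sigma^2+C_1(b^3+\nu^{-1}+d)\mu+C_1\delta^2C_*^2a^2.
\end{equation}

We claim that if $\kappa$ is small, then
\begin{equation}\label{eq:mainterm}
\mathcal I\leq\delta\dv w-\kappa b^2\mu\quad\text{wherever }\Phi(\br H)\geq R+1.
\end{equation}
At such a point outside $X$ we have $\br HS(\br H)=I$, so
\[\mathcal I=-b^2\chi^2+\dv u=\delta\dv w-\kappa b^2\mu-(1-\kappa)b^2\chi^2.\]
At a point of $X$ we have $\chi=1$, so
\[\mathcal I-\delta\dv w+\kappa b^2\mu\leq-b^2+C\alpha\leq(C_2\kappa-1)b^2.\]
We fix $\kappa\leq1/C_2$, and the claim follows.

\smallskip\noindent\textbf{Choice of the remaining parameters.}
We now fix $b$, and then $\nu$ and $d$, subject to the previous requirements and so that
\begin{equation}\label{eq:choice}
C_1(b^3+\nu^{-1}+d)\leq\kappa b^2/2.
\end{equation}
Since $|H_{\widetilde f}-\br H|\leq C(b+\nu^{-1}+d)$, we can also arrange that
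\begin{equation}\label{eq:low}
\Phi_{\widetilde f}\leq R+2\quad\text{wherever }\Phi(\br H)<R+1.
\end{equation}
Differentiating \eqref{eq:chain} and using \eqref{eq:v}, we get $|\nabla H_{\widetilde f}|\leq C_3(\sigma+\nu\mu+\delta C_*a)$. Define the $1$-slow function
\[\widetilde\sigma=C_3L^{-1}(\sigma+\nu\mu+\delta C_*a).\]
Recall that $\sigma$, $\mu$, and $\delta C_*a$ are at most $1$. We may thus fix $L$, independently of $C_*$ and $\delta$, so large that
\begin{equation}\label{eq:sigma}
\widetilde\sigma\leq d\quad\text{and}\quad\widetilde\sigma^2\leq\tfrac12\sigma^2+\tfrac12\kappa b^2\mu+\delta^2C_*^2a^2.
\end{equation}
Finally, we fix $\delta$ so that $\delta C_*\leq\kappa b^2$ and $(C_1+1)\delta C_*^2\leq1$. Where $\Phi(\br H)<R+1$, inequality \eqref{eq:step} follows from \eqref{eq:low} and $\widetilde\sigma\leq1$. At all other points it follows by combining \eqref{eq:change}, \eqref{eq:mainterm}, \eqref{eq:choice}, and \eqref{eq:sigma}.
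\end{proof}

\subsection{Proof of the correction theorem}

\begin{proof}[Proof of Theorem \ref{theorem:correction}]
The function $H_F$ has compact support in $W$. Let $M=\max\Phi_F+R+5$. Take $d$ and $L$ from Lemma \ref{lemma:step}, then $C_*$ from Lemma \ref{lemma:budget}, and then $\delta$ from Lemma \ref{lemma:step}. Choose $r_0>0$ so that $r_0|\nabla H_F|\leq d$ and the closure $Y$ of $N_{8r_0}(\supp H_F)$ lies in $W$. Define $\varepsilon_0\in(0,1)$ and $\varepsilon$ by
\[R+3+\delta\log(1/\varepsilon_0)=M\quad\text{and}\quad\varepsilon=\varepsilon_0r_0^n.\]

Suppose that $m_n(U\cap W)\leq\varepsilon$ and apply Lemma \ref{lemma:budget} to $U\cap W$. We construct diffeomorphisms $f_j$ and $r_j$-slow functions $\sigma_j$ such that
\begin{equation}\label{eq:induction}
r_j|\nabla H_{f_j}|\leq\sigma_j\leq d\quad\text{and}\quad\Phi_{f_j}+\sigma_j^2\leq R+3+\delta\Lambda_j.
\end{equation}
By Lemma \ref{lemma:budget} \ref{budget:i} we have $R+3+\delta\Lambda_0\geq M-1$, so we may take $f_0=F$ and $\sigma_0=d$. If \eqref{eq:induction} holds for $j$, then $\Phi_{f_j}\leq M$, again by Lemma \ref{lemma:budget} \ref{budget:i}. Hence Lemma \ref{lemma:step} applies to $r_j,f_j,w_j,\sigma_j,a_j$ and yields $f_{j+1}$ and $\sigma_{j+1}$. By \eqref{eq:step}, Lemma \ref{lemma:budget} \ref{budget:iii}, and the inequality $\Lambda_{j+1}\geq0$, they satisfy \eqref{eq:induction} for $j+1$.

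Since $\sum_j4r_j\leq8r_0$, all maps $f_j$ agree with $F$ outside $Y$. They are uniformly quasiconformal by \eqref{eq:dilatation}. By \ref{q:compact}, a subsequence converges to a quasiconformal homeomorphism $f$ that equals $F$, and is therefore conformal, outside $Y$. Let $K=\exp(n\sqrt{R+4})$, which depends only on $n$. If $B$ is a ball with $\br B\subset U\cap W$, then by \eqref{eq:induction} and Lemma \ref{lemma:budget} \ref{budget:ii} we have $\Phi_{f_j}\leq R+4$ in $B$ for all large $j$. By \eqref{eq:dilatation} and \ref{q:compact}, $f$ is $K$-quasiconformal in $B$. Thus $f$ is $K$-quasiconformal in $U$.
\end{proof}

\section{Sets of positive measure}\label{section:positive}

\begin{proof}[Proof of Theorem \ref{theorem:positive}]
Let $K$ be the constant of Theorem \ref{theorem:correction}. For $t\in(0,1/4)$ choose a radial diffeomorphism $F_t$ with $F_t(x)=x/2$ for $|x|\leq1-2t$ and $F_t(x)=x$ for $|x|\geq1-t$. Let $\varepsilon(t)$ be given by Theorem \ref{theorem:correction} for $F_t$ and $W=\{1-3t<|x|<1\}$.

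We call a closed ball $B=\br B(x,r)$ \textit{$t$-good} if $x\in E$ and $m_n(B\setminus E)\leq\varepsilon(t)r^n$, and we call $\br B(x,(1-3t)r)$ its \textit{core}. After scaling, Theorem \ref{theorem:correction} provides for each $t$-good ball $B$ a homeomorphism $f_B$ of $\R^n$ that is the identity outside $B$, is a similarity of ratio $1/2$ on the core, and is $K$-quasiconformal in $\R^n\setminus E$.

Choose $t_k\in(0,1/4)$ with $(1+3n\,m_n(N_1(E)))\sum_kt_k<\theta$. Set $E_0=E$ and $O_0=\R^n$. Suppose that a compact set $E_{k-1}\subset E$ and an open set $O_{k-1}$ containing almost all of $E_{k-1}$ have been defined. By the Lebesgue density theorem and the Vitali covering theorem, there is a finite family $\mathcal B_k$ of disjoint $t_k$-good balls in $O_{k-1}$, with radii less than $1/k$, that covers $E_{k-1}$ up to a set of measure at most $t_k$. Let $O_k$ be the union of the interiors of their cores and let $E_k=E\cap\br{O_k}$. The balls lie in $N_1(E)$, so
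\[m_n(E_{k-1}\setminus E_k)\leq t_k+3nt_k\,m_n(N_1(E)).\]
Hence the compact set $E'=\bigcap_kE_k$ satisfies $m_n(E\setminus E')<\theta$.

Let $T_k$ be the homeomorphism that equals $f_B$ on each $B\in\mathcal B_k$ and is the identity elsewhere. Set $f_0=\mathrm{id}$ and $f_k=f_{k-1}\circ T_k$. Inductively, $f_k$ is a similarity of ratio $2^{-k}$ on the core of each ball of $\mathcal B_k$. Thus $f_k$ is the composition of $f_B$ with a similarity in a neighborhood of each $B\in\mathcal B_k$, and it equals $f_{k-1}$ outside these balls. It follows that every $f_k$ is $K$-quasiconformal in $\R^n\setminus E$.

For $l\geq k$ we have $f_l=f_{k-1}$ outside the balls of $\mathcal B_k$, and for $B\in\mathcal B_k$ the set $f_l(B)=f_{k-1}(B)$ has diameter at most $2^{2-k}$. Therefore $f_l$ converges uniformly to a continuous map $f$ that equals $f_{k-1}$ outside the balls of $\mathcal B_k$ and satisfies $f(B)\subset f_{k-1}(B)$ for $B\in\mathcal B_k$. Two distinct points do not lie in the same ball of $\mathcal B_k$ when $k$ is large, so $f$ is injective. Being the identity outside a compact set, $f$ is a homeomorphism of $\R^n$. Each point outside $E$ has a neighborhood that misses the balls of $\mathcal B_k$ for large $k$, so $f$ is $K$-quasiconformal in $\R^n\setminus E$. Finally,
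\[m_n(f(E'))\leq\sum_{B\in\mathcal B_{k+1}}m_n(f_k(B))\leq2^{-kn}m_n(N_1(E))\]
for every $k$, so $m_n(f(E'))=0$.

If $\theta<m_n(E)$, then $m_n(E')>0$ and $f$ is not quasiconformal, by \ref{q:measure}. Every closed set of positive measure contains a compact set of positive measure, so no such set is $\QCH$-removable.
\end{proof}

\end{document}
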